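# Walrasian Equilibrium with Near-Linear Communication, and in $\tilde O(\sqrt m)$ Rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a market with $m$ goods and strong gross substitutes buyers. We show that an exact Walrasian equilibrium can be found with $\tilde O(m)$ bits of communication per buyer, which is optimal up to logarithmic factors. A second auction finds it in $\tilde O(\sqrt m)$ rounds of polynomially many queries. The previous bounds were $\tilde O(m^2)$ bits and $\tilde O(m)$ rounds.

Both results hold for general $\mathrm L^\natural$-convex minimization. They settle the randomized communication complexity of matroid intersection and minimum $s$–$t$ cut up to logarithmic factors. They also minimize any integer submodular function with polynomially bounded values in a sublinear number of rounds.

## 1. Introduction

A market has $m$ goods and $n\ge2$ buyers. Good $j$ has $b_j\in\{1,\dots,B\}$ indivisible units. Buyer $a$ has a nondecreasing strong gross substitutes valuation $v_a$ with values in $\{0,\dots,U\}$. The notation $\tilde O$ hides powers of $\log(nmBU)$. "With high probability" (w.h.p.) means with failure probability below any prescribed inverse polynomial.

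Eickhoff, Neuwohner, Peis, Rieken, Vargas Koch and Végh [1] speed up one price update of a dynamic auction for such markets. They find the required overdemanded set with $n$ demand queries and $O(nm^3)$ exchange queries. The auction may still need $U$ unit updates, and the bound for long updates is $nmB$.

Dynamic auctions are motivated by the cost of communicating valuations. So we ask two questions about the whole auction.

* **How many bits are needed?** Each buyer has a private channel to the auctioneer. Randomness is shared and, as usual in communication complexity, local computation is free.
* **How many rounds are needed?** A round is a batch of polynomially many non-adaptive queries.

### Previous results

Nisan and Segal [2] showed that polynomial communication suffices for gross substitutes. Paes Leme and Wong [3] find Walrasian prices with $\tilde O(m)$ successive aggregate demand queries. This gives $\tilde O(m)$ rounds and $\tilde O(m^2)$ bits per buyer.

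Near-linear two-party protocols are known for bipartite matching and transshipment [4]. For minimum $s$–$t$ cut with edge capacities, the best bound was $\tilde O(m^{3/2})$ on $m$ vertices [5, 6].

Submodular function minimization (SFM) with integer values bounded by $U$ takes $\tilde O(m)$ rounds [7], or $\tilde O(m^{1/3}U^{2/3})$ rounds [8]. Neither bound is sublinear when $U\ge m$.

The table lists the best bounds known to us.

| Problem | Before | This paper | Lower bound |
|---|---|---|---|
| Walrasian prices, bits per buyer | $\tilde O(m^2)$ [3] | $\tilde O(m)$ | $\Omega(m)$ |
| Two-party matroid intersection, bits | $\tilde O(m^{3/2})$, via [9] | $\tilde O(m)$ | $\Omega(m)$ |
| Two-party minimum $s$–$t$ cut, bits | $\tilde O(m^{3/2})$ [5, 6] | $\tilde O(m)$ | $\Omega(m)$ |
| Walrasian prices, rounds | $\tilde O(m)$ [3] | $\tilde O(\sqrt m)$ | |
| SFM with $m\le U\le \mathrm{poly}(m)$, rounds | $\tilde O(m)$ [7, 8] | $\tilde O(\sqrt m)$ | $\tilde\Omega(m^{1/3})$ [10] |
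| Matroid intersection, rounds of rank queries | $\tilde O(m^{2/3})$ [11] | $\tilde O(\sqrt m)$ | $\tilde\Omega(m^{1/3})$ [10] |

The lower bounds in the second and third rows are the standard reductions from set disjointness.

### New results

**Theorem A.** There is a protocol that w.h.p. finds the minimal (or maximal) Walrasian price vector and an equilibrium allocation, in which each buyer sends and receives $\tilde O(m)$ bits. Any bounded-error protocol in which the auctioneer learns an equilibrium allocation needs $\Omega(nm)$ bits in total on some markets.

**Theorem B.** There is an auction that w.h.p. finds the minimal (or maximal) Walrasian price vector in $\tilde O(\sqrt m)$ rounds. It uses $\mathrm{poly}(m,\log(nBU))$ aggregate demand queries and real-arithmetic operations. With polynomially many individual demand and value queries per round, it also finds an equilibrium allocation.

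**Corollary C.** On a ground set of size $m$, with integer data bounded by $U$, the following can be done exactly, w.h.p.

1. A sum of submodular functions held by different parties can be minimized with $\tilde O(m)$ bits per party. This includes the overdemanded-set problem of [1]. It also includes minimum $s$–$t$ cut in a capacitated digraph on $m$ vertices whose arcs are split among the parties.
2. SFM can be solved in $\tilde O(\sqrt m)$ rounds of $\mathrm{poly}(m,\log U)$ evaluation queries.
3. Weighted matroid intersection and matroid union can be solved with $\tilde O(m)$ bits per party, each party holding one matroid. They can also be solved in $\tilde O(\sqrt m)$ rounds of rank queries.

Theorems A and B use different auctions. Both assume truthful answers, and neither has monotone prices. We do not claim that the local computation in Theorem A takes polynomial time. The gap between $m^{1/3}$ and $m^{1/2}$ rounds remains open.

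### Ideas and credit

The protocols of [4] run a cutting-plane method in which every cut is a single edge. A general valuation has no such short cuts. Our main structural result, Lemma 5, supplies a substitute. Every $\mathrm L^\natural$-convex function lies above an affine function plus a weighted graph, and the graph accounts for its curvature at any prescribed metric scale, up to logarithmic factors. We sample one term of this minorant per step and apply continuous exponential weights. The lemma builds on Slepian's Gaussian comparison [12].

For Theorem B we follow a central path of Gaussian distributions, as in a short-step interior-point method. Gaussian smoothing is standard in parallel optimization [8, 13], and our potential is the objective of Gaussian variational inference [14]. The new fact, Lemma 7, is that substitutability makes this potential well conditioned jointly in the mean and the covariance.

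## 2. Two theorems on $\mathrm L^\natural$-convex functions

For $y\in\mathbb R^m$ put $y_0=0$. A *pair* is $e=(i,j)$ with $0\le j<i\le m$. There are at most $m^2$ pairs. Write $\Delta_ey=y_i-y_j=\chi_e\cdot y$.

A convex function $f:\mathbb R^m\to\mathbb R$ is *$\mathrm L^\natural$-convex* if $(t,y)\mapsto f(y-t\mathbf 1)$ is submodular on the lattice $\mathbb R^{m+1}$. For smooth $f$, the Hessian of this lifted function has zero row sums and nonpositive off-diagonal entries. Therefore

$$\nabla^2f(y)=\sum_e H_e(y)\,\chi_e\chi_e^{\top},\qquad H_e(y)\ge0. \tag{1}$$

The class contains all separable convex functions. It is closed under sums, translations and averaging, and hence under mollification.

Fix an integer $K\ge m,n$ and put $L=\ln K$. Call $f$ *admissible* if it is $\mathrm L^\natural$-convex and $|f(x)-f(y)|\le K\|x-y\|_\infty$. Let $Q=[-K,K]^m$.

**Theorem 1.** Suppose $n$ parties hold admissible functions $f_1,\dots,f_n$, and $f=\sum_af_a$ has a global minimizer in $Q$. There is a public-coin protocol in which each party exchanges $mL^{O(1)}$ bits with a coordinator. With probability at least $1-1/K$, everyone learns the same point $y$ with $f(y)\le\min f+1/K$.

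**Theorem 2.** Suppose $f$ is admissible and has a global minimizer in $Q$. With probability at least $1-1/K$, a point $y$ with $f(y)\le\min f+1/K$ can be found in $O(\sqrt m\,L^9)$ rounds. The algorithm uses $\mathrm{poly}(m,L)$ subgradient queries and real-arithmetic operations.

We may enlarge $K$, so we assume that it exceeds a large absolute constant. Inequalities such as $O(L)\le L^2$ and $L^{12}\le K$ are then used without comment. We have not optimized the powers of $L$.

## 3. Graph minorants

Put $R=K^2$, $\tau=K^{-5}$ and $\delta=L^{-3}$. Given numbers $\sigma_e$, call $z\in\mathbb R^m$ *$\sigma$-Lipschitz* if $|\Delta_ez|\le\sigma_e$ for all pairs $e$.

**Lemma 3.** Let $f$ be admissible. Let $X,X'$ be Gaussian vectors with the same mean, such that $\operatorname{Var}\Delta_eX\ge\operatorname{Var}\Delta_eX'$ for all $e$. Then $\mathbb Ef(X)\ge\mathbb Ef(X')$.

*Proof.* By mollification we may assume that $f$ is smooth with bounded Hessian. Take $X,X'$ independent with mean $\mu$, and let $X_t=\mu+\sqrt t(X-\mu)+\sqrt{1-t}(X'-\mu)$. Gaussian integration by parts and (1) give

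$$\frac d{dt}\mathbb Ef(X_t)=\frac12\sum_e\mathbb E[H_e(X_t)]\,(\operatorname{Var}\Delta_eX-\operatorname{Var}\Delta_eX')\ge0.\qquad\square$$

The next lemma replaces the Gaussian by an arbitrary distribution, about which we know only pairwise first moments.

**Lemma 4.** Let $f$ be admissible. Let $Y$ be a random vector in $[-R,R]^m$ with $\mathbb EY=0$ and $\mathbb E|\Delta_eY|\ge\sigma_e\ge\tau$ for all $e$. Then every $\sigma$-Lipschitz $z$ satisfies

$$\tfrac12\big(f(\delta z)+f(-\delta z)\big)\le\mathbb Ef(Y)+K^{-2}.$$

*Proof.* Let $N=K^8$ and let $Y^1,\dots,Y^N$ be independent copies of $Y$. Choose weights $\alpha_l$ proportional to $1/l$ and summing to 1. Then $\alpha_l\ge1/(9Ll)$.

Fix $e$. The variable $J=10L|\Delta_eY|/\sigma_e$ is at most $N$, so

$$\sum_{l=1}^N\Pr[J\ge l]=\mathbb E\lfloor J\rfloor\ge10L-1.$$

By independence, some $l$ has $|\Delta_eY^l|\ge l\sigma_e/(10L)$, except with probability $\exp(1-10L)$. A union bound shows that, with probability at least $1-3K^{-8}$,

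$$\max_l\alpha_l|\Delta_eY^l|\ge\frac{\sigma_e}{90L^2}\quad\text{for every }e. \tag{2}$$

Let $\gamma,\gamma_1,\dots,\gamma_N$ be independent standard normals. Define

$$t_l=\frac12+\frac{\gamma_l}{10\sqrt L},\qquad X=\sum_l\alpha_lt_lY^l.$$

*Upper bound on $\mathbb Ef(X)$.* Let $t_l'$ be $t_l$ clipped to $[0,1]$. The Gaussian tail bound gives $\mathbb E|t_l-t_l'|\le K^{-12}$. By convexity,

$$f\Big(\sum_l\alpha_lt_l'Y^l\Big)\le\sum_l\alpha_l\big(t_l'f(Y^l)+(1-t_l')f(0)\big).$$

Since $f(0)\le\mathbb Ef(Y)$, we obtain $\mathbb Ef(X)\le\mathbb Ef(Y)+KR\cdot K^{-12}$.

*Lower bound on $\mathbb Ef(X)$.* Condition on all the $Y^l$. Then $X$ is Gaussian with mean $\mu=\frac12\sum_l\alpha_lY^l$. If (2) holds, the standard deviation of $\Delta_eX$ is at least $\sigma_e/(900L^{5/2})\ge2\delta|\Delta_ez|$. By Lemma 3,

$$\mathbb E[f(X)\mid Y^1,\dots,Y^N]\ge\mathbb E_\gamma f(\mu+2\delta\gamma z)\ge\tfrac12\big(f(\mu+\delta z)+f(\mu-\delta z)\big).$$

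The second inequality holds because $t\mapsto f(\mu+tz)+f(\mu-tz)$ is even and convex, and $\mathbb E|2\gamma|\ge1$.

If (2) fails, the left side is still at least $f(\mu)$. So the same bound holds with an additive loss of at most $K\|z\|_\infty\le KR$.

Now average over the $Y^l$ and apply Jensen's inequality, using $\mathbb E\mu=0$. The total error is at most $KR(K^{-12}+3K^{-8})\le K^{-2}$. $\square$

Duality turns this comparison into a graph.

**Lemma 5 (graph minorant).** Let $f$ be admissible, $\bar y\in\mathbb R^m$, and $\sigma_e\in[\tau,R/2]$ for all $e$. There are $\psi\ge f(\bar y)$, $g\in\mathbb R^m$ and weights $G_e\ge0$ such that:

* **(a)** $f(\bar y+y)\ge\psi+g\cdot y+\sum_eG_e(|\Delta_ey|-\sigma_e)$ whenever $\|y\|_\infty\le R$;
* **(b)** $\frac12\big(f(\bar y+\delta z)+f(\bar y-\delta z)\big)\le\psi+K^{-2}$ for every $\sigma$-Lipschitz $z$;
* **(c)** $\sum_eG_e\le2K$ and $\|g\|_1\le2K$.

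*Proof.* Define

$$\Psi(u,s)=\inf\big\{\mathbb Ef(\bar y+Y):\ Y\in[-R,R]^m,\ \mathbb EY=u,\ \mathbb E|\Delta_eY|\ge s_e\ \text{for all }e\big\}.$$

Mixing distributions shows that $\Psi$ is convex. It is also bounded below and nondecreasing in $s$.

The uniform distribution on $\{\pm R\}^m$ has mean zero and $\mathbb E|\Delta_eY|=R$ for every $e$. Mixing it with a point mass shows that $\Psi$ is finite near $(0,\sigma)$. So $\Psi$ has a subgradient $(g,G)$ at that point, and $G\ge0$ by monotonicity.

Put $\psi=\Psi(0,\sigma)$. Jensen's inequality gives $\psi\ge f(\bar y)$. Lemma 4, applied to $f(\bar y+\cdot)$, gives (b). The point mass at $y$ gives $f(\bar y+y)\ge\Psi\big(y,(|\Delta_ey|)_e\big)$, and the subgradient inequality then gives (a).

Averaging (a) over $\{\pm R\}^m$ yields $KR\ge\frac R2\sum_eG_e$. Taking $y=R\operatorname{sign}(g)$ in (a) yields $KR\ge R\|g\|_1-\frac R2\sum_eG_e$. These two inequalities prove (c). $\square$

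## 4. The protocol: proof of Theorem 1

### Tools

We use three published results.

**Tree embeddings** [15, 16]. For any metric $\sigma$ on $\{0,\dots,m\}$ there is a random spanning tree $T$ on these points, with edge lengths $\sigma_e$, in which every pair has expected distance $O(L)$ times its distance in $\sigma$.

Every $g\in\mathbb R^m$ has a unique expansion $g=\sum_{e\in T}x_e\chi_e$, and $x$ is linear in $g$. By linear programming duality,

$$\|g\|_\sigma:=\max\{g\cdot z: z\text{ is }\sigma\text{-Lipschitz}\}=\min\Big\{\sum_e\sigma_e|c_e|:\ \sum_ec_e\chi_e=g\Big\}.$$

Rerouting an optimal $c$ along $T$ therefore gives

$$\mathbb E_T\sum_{e\in T}\sigma_e|x_e|\le O(L)\,\|g\|_\sigma. \tag{3}$$

**Perfect $\ell_1$ sampling** [17]. Consider a stream of $K^{O(1)}$ signed integer updates, each of size $K^{O(1)}$, to a vector $w$ of dimension $K^{O(1)}$. There is a streaming algorithm with $L^{O(1)}$ bits of memory that, if $w\ne0$, outputs $k$ with probability $|w_k|/\|w\|_1$, up to total variation error $K^{-8}$. (Pad the dimension to a power of $K$ if necessary.)

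By passing the memory from party to party through the coordinator, we can sample from a sum $w=\sum_aw^a$ with $L^{O(1)}$ bits per party.

**Borell's lemma** [18]. If $\xi$ is an affine function of a log-concave random vector, then $\Pr[|\xi|>t\,\mathbb E|\xi|]\le C\exp(-ct)$ for absolute constants $C,c>0$.

### One step

Everyone maintains the same log-concave probability density $\nu$ on $Q$, initially uniform. Let $\eta=L^{-5}$.

1. Everyone computes
$$\bar y=\mathbb E_\nu y,\qquad s_e=\mathbb E_\nu|\Delta_e(y-\bar y)|,\qquad\sigma_e=s_e/2+\tau.$$
Then $\sigma$ is a metric with $\tau\le\sigma_e\le3K$. A tree $T$ for $\sigma$ is drawn with public coins.

2. Party $a$ applies Lemma 5 to $(f_a,\bar y,\sigma)$ and obtains $\psi^a,g^a,G^a$, chosen independently of $T$. She expands $g^a=\sum_{e\in T}x_e^a\chi_e$ and forms a vector $w^a$ with two kinds of coordinates. Each coordinate $k$ comes with a publicly known function $\phi_k$.
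   * For each $e\in T$, the entry is $\sigma_ex_e^a$, and $\phi_k(y)=\Delta_e(y-\bar y)/\sigma_e$.
   * For each pair $e$, the entry is $\sigma_eG_e^a$, and $\phi_k(y)=(|\Delta_e(y-\bar y)|-s_e)/\sigma_e$.

3. The parties round their entries down to multiples of $K^{-20}$ and draw one $\ell_1$ sample $k$ from the sum of the rounded vectors. They report their rounded $k$-th entries. The coordinator announces the sign $\varsigma$ of the sum of these entries. Put $\ell=\varsigma\phi_k$, or $\ell=0$ if the sampler fails.

4. Everyone replaces $\nu$ by the density proportional to $\nu\exp(-\eta\ell)$.

By Lemma 5(c), all entries are bounded by $K^{O(1)}$. So a step costs $L^{O(1)}$ bits per party.

Entries of the second kind are nonnegative. Hence $\ell$ is always convex, and $\nu$ stays log-concave. By construction $\mathbb E_\nu\ell=0$.

### Analysis

Fix a global minimizer $y^*\in Q$ and let $f^*=f(y^*)$.

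**Lemma 6.** If $f(\bar y)\ge f^*+\frac1{2K}$, then $\mathbb E\,\ell(y^*)\le-\Omega(L^{-4})$, where the expectation is over the randomness of the step.

*Proof.* Let $\psi,g,G,w$ be the sums of the parties' unrounded objects. Define

$$P=\sum_eG_e\sigma_e,\qquad W=\psi-f^*+P.$$

Since $\psi\ge f(\bar y)$, we have $W\ge P$ and $W\ge\frac1{2K}$.

*The signal at $y^*$ is of order $W$.* Sum Lemma 5(a) over the parties at the point $y^*$, and use $s_e=2\sigma_e-2\tau$:

$$\begin{aligned}
\sum_kw_k\phi_k(y^*)&=g\cdot(y^*-\bar y)+\sum_eG_e\big(|\Delta_e(y^*-\bar y)|-s_e\big)\\
&\le f^*-\psi+\sum_eG_e(\sigma_e-s_e)\\
&=-W+2\tau\sum_eG_e\ \le\ -W/2.
\end{aligned}\tag{4}$$

The last inequality uses $\sum_eG_e\le2K^2$.

*The norm of $w$ is not much larger than $W$.* Let $z$ be $\sigma$-Lipschitz. Summing parts (a) and (b) of Lemma 5 over the parties gives

$$f^*+(\psi+\delta\,g\cdot z-P)\le f(\bar y-\delta z)+f(\bar y+\delta z)\le2\psi+2/K.$$

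Hence $\delta\|g\|_\sigma\le W+2/K\le5W$. By (3),

$$\mathbb E_T\|w\|_1\le O(L)\|g\|_\sigma+P\le O(L^4)\,W.$$

*Conclusion.* For an exact sample from the unrounded vector, (4) and Jensen's inequality give

$$\mathbb E\,\ell(y^*)=\mathbb E_T\frac{\sum_kw_k\phi_k(y^*)}{\|w\|_1}\le-\frac W{2\,\mathbb E_T\|w\|_1}\le-\Omega(L^{-4}).$$

It remains to account for errors. We have $|\phi_k(y^*)|\le4K^6$, so (4) implies $\|w\|_1\ge K^{-8}$. Rounding changes $w$ by at most $2K^{-17}$ in $\ell_1$. Thus rounding and the sampler's error together change $\mathbb E\,\ell(y^*)$ by at most $1/K$. $\square$

We track the potential $\ln\nu(y^*)$. One step increases it by

$$-\eta\,\ell(y^*)-\ln\mathbb E_\nu\exp(-\eta\ell).$$

For the sampled pair $e$, we have $|\ell|\le|\Delta_e(y-\bar y)|/\sigma_e+2$ and $s_e\le2\sigma_e$. So Borell's lemma gives $\ell$ exponential tails under $\nu$, with absolute constants. Since $\mathbb E_\nu\ell=0$, it follows that $\ln\mathbb E_\nu\exp(-\eta\ell)=O(\eta^2)$. Under the hypothesis of Lemma 6, the expected increase is therefore at least

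$$\Omega(L^{-9})-O(L^{-10})\ge L^{-10}.$$

Run $t_{\max}=\lceil mL^{12}\rceil$ steps. Each $\ell$ is $(2/\tau)$-Lipschitz in $\|\cdot\|_\infty$, so $\ln\nu$ stays $K^7$-Lipschitz on $Q$. Integrating $\nu$ over a subcube of $Q$ of side $K^{-7}$ containing $y^*$ gives $\ln\nu(y^*)\le1+7mL$. The initial value is $-m\ln(2K)$. So the total increase never exceeds $10mL$.

Let $\theta$ be the number of steps made before first reaching $f(\bar y)<f^*+\frac1{2K}$. Summing conditional expectations gives

$$L^{-10}\,\mathbb E\min(\theta,t_{\max})\le10mL.$$

Hence $\Pr[\theta\ge t_{\max}]\le10/L\le1/3$.

Repeat the whole procedure $\lceil L\rceil$ times. In every step, each party also reports $f_a(\bar y)-f_a(0)$ to precision $K^{-3}$. At the end the coordinator names the step with the smallest total. With probability at least $1-1/K$, its $\bar y$ is within $1/K$ of optimal. This proves Theorem 1. $\blacksquare$

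## 5. A Gaussian central path: proof of Theorem 2

Let $\lambda=K^{-5}$ and $h(y)=f(y)+\frac\lambda2\|y\|^2$. In this section, $\|\cdot\|$ is the Euclidean norm on vectors, the Frobenius norm on matrices, and the combined Euclidean norm on pairs of these. Let $Z\sim N(0,I_m)$.

A *state* consists of $0<\beta\le2K^3$, a point $p$, and an invertible matrix $A$. Think of it as a distribution $p+AZ$ of prices. Define

$$\varphi(z)=\beta h(p+Az),\qquad M=\mathbb E[\nabla\varphi(Z)Z^\top],\qquad r=\big(\mathbb E\nabla\varphi(Z),\ M-I\big).$$

By Gaussian integration by parts, $M$ is the Hessian of $u\mapsto\mathbb E\varphi(u+Z)$ at $0$. In particular it is symmetric. Call the state *centered* if $\|r\|\le L^{-3}$.

### The algorithm

Start with $\beta=K^{-11}$, $p=0$ and $A=(\beta\lambda)^{-1/2}I$. While $\beta<K^3$, do the following.

1. In one round of queries, compute an estimate $\hat r$, with symmetric matrix part, such that $\|\hat r-r\|\le L^{-8}$.
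2. Set $(u,D)=-L^{-2}\hat r$ and $\gamma=L^{-8}/\sqrt m$. Update
$$p\leftarrow p+Au,\qquad A\leftarrow A(I+D),\qquad\beta\leftarrow(1+\gamma)\beta.$$

Finally, output $p$. There are $O(\sqrt m\,L^9)$ iterations.

Initially, $\varphi(z)$ is $\frac12\|z\|^2$ plus a function whose gradient has norm at most $K\sqrt{\beta/\lambda}=K^{-2}$. So the initial state is centered.

### Local conditioning

Suppose $\|r\|\le1/4$. Then $\beta\lambda A^\top A\preceq M\preceq2I$. Consequently $\beta\|A\|_{\rm op}\le\sqrt{2\beta/\lambda}\le2K^4$, and

$$\nabla\varphi(z)=\beta\lambda A^\top(p+Az)+\xi(z),\qquad\|\xi(z)\|\le2K^5. \tag{5}$$

For a vector $u$ and a small symmetric matrix $D$, let $T=I+D$ and define

$$\Phi(u,D)=\mathbb E\varphi(u+TZ)-\ln\det T.$$

Then $\nabla\Phi(0,0)=r$. Write $M(u,D)$ for the Hessian of $\Phi$ in $u$, so that $M(0,0)=M$.

**Lemma 7.** In a centered state, for all $\|(u,D)\|\le L^{-2}$,

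$$\tfrac12I\preceq M(u,D)\preceq2I\qquad\text{and}\qquad L^{-2}I\preceq\nabla^2\Phi(u,D)\preceq L^2I.$$

*Proof.* We prove this for smooth $f$, assuming only $\|r\|\le1/4$. The general case follows by mollification, since $r$ and the derivatives of $\Phi$ depend on $f$ only through Gaussian integrals with polynomial weights.

Let $w_e=A^\top\chi_e/\|A^\top\chi_e\|$. By (1), we can write $\nabla^2\varphi(z)=\sum_ec_e(z)w_ew_e^\top$ with $c_e\ge0$.

Let $X$ be any Gaussian vector with covariance at least $I/4$. Integration by parts and (5) give $\|\mathbb E\nabla^2\varphi(X)\|_{\rm op}\le2+4K^5$. Hence

$$\mathbb Ec_e(X)\le K^6. \tag{6}$$

Now let $X=u+TZ$. Define

$$\bar c_e=\mathbb E[c_e(X)+K^{-4}],\qquad\mathbb E_e[\,\cdot\,]=\mathbb E\big[(c_e(X)+K^{-4})\,\cdot\,\big]/\bar c_e.$$

We claim that, for every vector $a$ and matrix $S$,

$$\big|\mathbb E_e[a\cdot Z+Z^\top SZ-\operatorname{tr}S]\big|\le O(L)\,(\|a\|+\|S\|). \tag{7}$$

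To prove this, call the polynomial $q(Z)$. By symmetrizing and scaling, assume that $S$ is symmetric and $\|a\|+\|S\|=1/4$. Then $\mathbb E\exp(\pm q)=O(1)$. Tilting the law of $Z$ by $\exp(\pm q)$ gives a Gaussian with covariance $(I\mp2S)^{-1}\succeq\frac23I$. Under the tilted law, (6) applies to $X$. As $\bar c_e\ge K^{-4}$, we get $\mathbb E_e\exp(\pm q)=O(K^{10})$. Jensen's inequality proves (7).

*Stability of $M$.* Differentiating the density of $X$ shows that the derivative of $\ln\bar c_e$ in direction $(v,E)$ is

$$\mathbb E_e\big[Z^\top T^{-1}v+Z^\top T^{-1}EZ-\operatorname{tr}(T^{-1}E)\big].$$

By (7), $\ln\bar c_e$ is $O(L)$-Lipschitz. So on our ball, every $\bar c_e$ varies by a factor $1\pm O(1/L)$. Put $\tilde M=\sum_e\bar c_ew_ew_e^\top$. Since $0\preceq\tilde M-M(u,D)\preceq K^{-2}I$ and $\frac34I\preceq M\preceq\frac54I$, we conclude that

$$\tfrac12I\preceq M(u,D)\preceq\tilde M\preceq2I.$$

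*The full Hessian.* For a random vector $Y$, define the seminorm $\mathcal N(Y)=\big(\mathbb E\,Y^\top\nabla^2\varphi(X)Y\big)^{1/2}$. The second derivative of $\Phi$ in direction $(v,E)$ is

$$\mathcal Q=\mathcal N(v+EZ)^2+\|T^{-1/2}ET^{-1/2}\|^2.$$

The last term is $\Theta(\|E\|^2)$, and we have just shown that $\mathcal N(v)^2=\Theta(\|v\|^2)$. Applying (7) with $S=(Ew_e)(Ew_e)^\top$ gives

$$\mathcal N(EZ)^2\le\sum_e\bar c_e\,\mathbb E_e[(Ew_e\cdot Z)^2]\le O(L)\operatorname{tr}(E\tilde ME)\le O(L)\|E\|^2.$$

The triangle inequality now gives $\mathcal Q\le O(L)\|(v,E)\|^2$. It also gives

$$\|v\|^2\le2\mathcal N(v)^2\le4\mathcal N(v+EZ)^2+4\mathcal N(EZ)^2\le O(L)\,\mathcal Q.$$

Since also $\|E\|^2=O(\mathcal Q)$, the lemma follows. $\square$

**Lemma 8.** An iteration with $\|\hat r-r\|\le L^{-8}$ takes a centered state to a centered state.

*Proof.* The step satisfies $\|(u,D)\|\le2L^{-5}$. Let $\mathcal H$ be the average of $\nabla^2\Phi$ along it. By Lemma 7,

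$$\|\nabla\Phi(u,D)\|=\|r-L^{-2}\mathcal H\hat r\|\le(1-L^{-4})L^{-3}+L^{-8}.$$

After updating $p$ and $A$, but not yet $\beta$, the residual is

$$r'=(T\nabla_u\Phi,\ \Gamma),\qquad\Gamma=T\,M(u,D)\,T-I.$$

The gradient $\nabla_D\Phi$ is the symmetric part of $M(u,D)T-T^{-1}=T^{-1}\Gamma$. So

$$\langle\nabla_D\Phi,\Gamma\rangle=\operatorname{tr}(\Gamma T^{-1}\Gamma)\ge\|\Gamma\|^2/\|T\|_{\rm op}.$$

By Cauchy–Schwarz, it follows that

$$\|r'\|\le\|T\|_{\rm op}\|\nabla\Phi(u,D)\|\le L^{-3}-L^{-7}+O(L^{-8}).$$

Updating $\beta$ changes the residual to $(1+\gamma)r'+\gamma(0,I)$. Since $\gamma\|I\|=L^{-8}$, its norm is at most $L^{-3}$. $\square$

**Lemma 9.** In a centered state, $\varphi(0)\le\mathbb E\varphi(Z)\le\min\varphi+3m$.

*Proof.* The first inequality is Jensen's.

The function $u\mapsto\mathbb E\varphi(u+Z)$ has gradient of norm at most $L^{-3}$ at $0$. By Lemma 7 it is $\frac12$-strongly convex on the ball of radius $L^{-2}$. So it has a stationary point $u^*$ inside that ball, and $\mathbb E\varphi(Z)\le\mathbb E\varphi(u^*+Z)+L^{-5}$. For any $z^*$, convexity and stationarity give

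$$\mathbb E\varphi(u^*+Z)-\varphi(z^*)\le\mathbb E[\nabla\varphi(u^*+Z)\cdot(u^*+Z-z^*)]=\operatorname{tr}M(u^*,0)\le2m.\qquad\square$$

### Estimating the residual

Plain Gaussian sampling could need $\mathrm{poly}(K)$ queries, because rare points may have huge gradients. Submodularity confines such points to known directions, so we can use importance sampling.

**Lemma 10.** In a centered state, $\mathrm{poly}(m,L)$ non-adaptive subgradient queries give $\|\hat r-r\|\le L^{-8}$ with probability at least $1-K^{-3}$.

*Proof.* Subtract a constant so that $\min h=\min\varphi=0$. With $w_e$ as above, let $\varphi_e(t)=\min\{\varphi(z):w_e\cdot z=t\}$. We first show that

$$\varphi(z)\le2\sum_e\varphi_e(w_e\cdot z). \tag{8}$$

The lift $\tilde h(t,y)=h(y-t\mathbf 1)$ is nonnegative and submodular. It is therefore subadditive under both $\vee$ and $\wedge$. Let $y=p+Az$, with $y_0=0$. For distinct $i,j\in\{0,\dots,m\}$, let $x^{ij}$ minimize $\tilde h$ subject to $x_i=y_i$ and $x_j=y_j$. Then

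$$(y_0,y)=\bigvee_i\bigwedge_{j\ne i}x^{ij},$$

so $h(y)\le\sum_{i\ne j}\tilde h(x^{ij})$. The function $\tilde h$ is invariant under adding a constant to all coordinates. Hence $\beta\tilde h(x^{ij})=\varphi_e(w_e\cdot z)$ for the pair $e$ formed by $i$ and $j$. This proves (8).

Each $\varphi_e$ is convex and nonnegative. It is therefore at least $\varphi_e(t)$ on one of the two half-lines starting at $t$. Lemma 9 then gives $\varphi_e(t)\Pr[Z_1\ge|t|]\le3m$.

Put $\omega=\omega(z)=\max_e|w_e\cdot z|$. From (8) and the lower bound on Gaussian tails,

$$\varphi(z)\le O(m^3)(1+\omega)\exp(\omega^2/2).$$

Apply this bound at distance $1/(1+\omega)$ from $z$, in the direction of $\nabla\varphi(z)$. Convexity and $\varphi\ge0$ give

$$\|\nabla\varphi(z)\|\le O(m^3)(1+\omega)^2\exp(\omega^2/2). \tag{9}$$

Now sample as follows. Choose a pair $e$ uniformly, choose $t$ uniformly in $[-L,L]$, and draw $z$ as a standard Gaussian conditioned on $w_e\cdot z=t$. The density of $z$ relative to the standard Gaussian is

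$$\pi(z)=\operatorname{avg}_e\ \frac{\sqrt{2\pi}}{2L}\exp\big((w_e\cdot z)^2/2\big)\,\mathbf 1[|w_e\cdot z|\le L].$$

On the set $\mathcal G=\{z:\omega(z)\le L,\ \|z\|_\infty\le L\}$ we have $\pi(z)\ge\exp(\omega^2/2)/(m^2L)$. By (9), the estimator

$$\mathbf 1_{\mathcal G}(z)\,\big(\nabla\varphi(z),\ \nabla\varphi(z)z^\top\big)/\pi(z)$$

has norm at most $\mathrm{poly}(m,L)$. It takes one query to evaluate.

Its mean differs from $(\mathbb E\nabla\varphi(Z),M)$ only by the Gaussian integral outside $\mathcal G$. That region has probability at most $K^3\exp(-L^2/2)$. Also, (5) and centering give $\|\nabla\varphi(z)\|\le1+4K^5+2\|z\|$. By Cauchy–Schwarz, the bias is at most $K^{O(1)}\exp(-L^2/4)\le L^{-8}/2$.

Average $\mathrm{poly}(m,L)$ independent samples, symmetrize the matrix part and subtract $(0,I)$. Hoeffding's inequality, applied to each entry, completes the proof. $\square$

By Lemmas 8 and 10, all states are centered with probability at least $1-1/K$. At the end $\beta\ge K^3$, so Lemma 9 gives

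$$f(p)\le h(p)\le\min h+\frac{3m}{\beta}\le\min f+\frac\lambda2mK^2+\frac3{K^2}\le\min f+\frac1K.$$

This proves Theorem 2. $\blacksquare$

## 6. Exact equilibria and other consequences

Let $V_a(p)=\max_z\{v_a(z)-p\cdot z\}$ be the indirect utility of buyer $a$. Let $\Lambda(p)=\sum_aV_a(p)+b\cdot p$ be the Lyapunov function. We use two standard facts [19, Chapters 7, 8 and 11; 20].

* **(F1)** Each $V_a$ is $\mathrm L^\natural$-convex. For integer valuations,
$$V_a(p)=\int_0^1V_a(\lfloor p+\theta\mathbf 1\rfloor)\,d\theta. \tag{10}$$
The Lovász extension of a submodular set function is also $\mathrm L^\natural$-convex and satisfies (10).

* **(F2)** Even for real-valued strong gross substitutes valuations, $\min\Lambda$ equals the optimal welfare. The nonnegative minimizers of $\Lambda$ are the Walrasian price vectors. They form a lattice, and each of them supports every optimal allocation.

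If $p_j<0$, every buyer demands all of good $j$. If $p_j>U$, nobody demands it. Since $n\ge2$, the projection $p'$ of $p$ onto $[0,U]^m$ satisfies

$$\Lambda(p)\ge\Lambda(p')+\|p-p'\|_1. \tag{11}$$

Below, $K$ is always a sufficiently large polynomial in $nmBU$.

### Prices

Let $p_*$ be the minimal Walrasian price vector. By (10), $\lfloor p_*\rfloor$ is also Walrasian, so $p_*$ is integral. Put $\epsilon=1/(2m(U+1))$ and $f(p)=\Lambda(p)+\epsilon\,\mathbf 1\cdot p$.

Every integer vector $p\ne p_*$ has $f(p)\ge f(p_*)+\epsilon$. There are three cases.

* If $p$ is Walrasian, then $p\ge p_*$.
* If $p\in[0,U]^m$ is not Walrasian, then $\Lambda(p)\ge\min\Lambda+1$.
* If $p\notin[0,U]^m$, projecting it decreases $f$ by at least $1/2$, by (11).

The function $f$ satisfies (10), so $p_*$ is its global minimizer. If $f(p)\le f(p_*)+\epsilon/3$, then $\lfloor p+\theta\mathbf 1\rfloor=p_*$ for a set of $\theta$ of measure at least $2/3$. Thus rounding $p$ to the nearest integer vector gives $p_*$. Replacing $\epsilon\,\mathbf 1\cdot p$ by its negative gives the maximal prices in the same way.

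Theorem 1 now applies, with the linear terms assigned to buyer 1.

Theorem 2 applies too, because supply minus aggregate demand is a subgradient of $\Lambda$. Negative prices need never be posted: query at $\max(p,0)$, and set the aggregate demand for each negatively priced good $j$ to $nb_j$.

### Allocations

We first make the optimal allocation unique, using the isolation argument of [21]. Choose independent uniform numbers $\zeta_{aj}\in\{1,\dots,N\}$, for a large polynomial $N$. Replace $v_a(z)$ by

$$(mBN+1)v_a(z)+\zeta_a\cdot z.$$

The new valuations are strong gross substitutes, and every new optimal allocation was optimal before.

As a function of a single $\zeta_{aj}$, the optimal welfare is convex with slopes in $\{0,\dots,B\}$. So it has at most $B$ breakpoints. If there are two optimal allocations, some $\zeta_{aj}$ lies at a breakpoint. The optimum $z^*$ is therefore unique with probability at least $1-nmB/N$. From now on, $V_a$, $\Lambda$ and the optimal welfare $\mathrm{OPT}$ refer to the new market.

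Fix a buyer $a$ and a good $j$. Let $d$ be $\pm1/B$ times the $j$-th unit vector. Add $d\cdot z$ to buyer $a$'s valuation, which keeps it nondecreasing, and call the resulting Lyapunov function $\Lambda_d$. All other allocations were worse than $z^*$ by at least 1, so $z^*$ stays optimal. By (F2),

$$\min\Lambda_d=\mathrm{OPT}+d\cdot z_a^*. \tag{12}$$

*Rounds.* Scale by $B$ to restore integrality. Compute Walrasian prices for $\Lambda$ and for all $2nm$ functions $\Lambda_d$ in parallel. Demand queries in these markets are demand queries to the original buyers at shifted and scaled prices. For each market, one more demand query and one value query per buyer give the optimal welfare. Then (12) reveals $z^*$. This proves Theorem B.

*Communication.* Let $\rho>0$ be inverse-polynomially small. Write a tilde for smoothing by $\rho Z$, so that $\tilde V_a(p)=\mathbb EV_a(p+\rho Z)$. These functions are $\mathrm L^\natural$-convex.

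Choose a polynomial $\kappa$ that bounds the Euclidean Lipschitz constants of $\Lambda$ and every $\Lambda_d$. By (11), we may choose it to also bound the norm of every point that is within 1 of optimal for $\tilde\Lambda$ or for some $\Lambda_d$.

Use Theorem 1 to find $p$ with $\tilde\Lambda(p)\le\min\tilde\Lambda+1/K$. The gradient of $\tilde\Lambda$ is $(\kappa/\rho)$-Lipschitz, so

$$\|\nabla\tilde\Lambda(p)\|^2\le2\kappa/(\rho K).$$

Buyer $a$ privately computes $\bar z_a=-\nabla\tilde V_a(p)$. Let $p_d$ minimize $\Lambda_d$. The function $\Lambda_d$ arises from $\Lambda$ by replacing $V_a(\cdot)$ with $V_a(\cdot-d)$. So (12) and convexity give

$$\mathrm{OPT}+d\cdot z_a^*+\kappa\rho\sqrt m\ \ge\ \tilde\Lambda_d(p_d)\ \ge\ \tilde\Lambda(p)+\nabla\tilde\Lambda(p)\cdot(p_d-p)+d\cdot\bar z_a.$$

Since $\tilde\Lambda(p)\ge\mathrm{OPT}$,

$$d\cdot(\bar z_a-z_a^*)\le\kappa\rho\sqrt m+2\kappa\sqrt{2\kappa/(\rho K)}.$$

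Choose first $\rho$ and then $K$ so that the right side is less than $1/(2B)$. The bound holds for every $j$ and both signs of $d$, so $\|\bar z_a-z_a^*\|_\infty<1/2$. Each buyer rounds $\bar z_a$ and sends the result, using $\tilde O(m)$ bits. By (F2), this allocation and the prices $p_*$ of the original market form an equilibrium.

### The lower bound

Let $b_j=n-1$ for all $j$. Each buyer $a<n$ holds a uniformly random $x_a\in\{0,1\}^m$ and has valuation $v_a(z)=\sum_j2x_{aj}\min(z_j,1)$. Buyer $n$ has $v_n(z)=\sum_jz_j$. These valuations are separable and concave, hence strong gross substitutes.

The unique optimal allocation gives $x_a$ to each buyer $a<n$. By Fano's inequality, an auctioneer who learns it with bounded error receives $\Omega(nm)$ bits. For $n=2$ the minimal Walrasian price vector is $x_1$, so the prices alone need $\Omega(m)$ bits. This completes the proof of Theorem A. $\blacksquare$

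### Proof of Corollary C

Let $F_1,\dots,F_n$ be integer submodular functions with $F_a(\emptyset)=0$ and $|F_a|\le U$. Let $\hat F_a$ be their Lovász extensions, and define

$$f(y)=\sum_a\hat F_a(y)+(2nU+1)\sum_j\operatorname{dist}(y_j,[0,1])+\frac{\mathbf 1\cdot y}{2m}.$$

This is a sum of admissible functions, and it satisfies (10). Each partial derivative of $\sum_a\hat F_a$ is at most $2nU$ in absolute value. So the unique integer minimizer of $f$ is the indicator vector of the minimal minimizer of $\sum_aF_a$, with margin $1/(2m)$. As above, it is recovered by rounding an approximate minimizer.

Theorem 1 gives part 1. A subgradient of a Lovász extension takes one round of $m$ evaluations, so Theorem 2 gives part 2.

For part 3, matroid union is the unit-supply market whose valuations are the rank functions.

For weighted intersection, discard elements of nonpositive weight and use two buyers. Buyer 1 values a set at the maximum weight of a subset independent in the first matroid. Buyer 2 values a set at $mU+1$ times its rank in the dual of the second matroid. Both valuations are weighted matroid rank functions, so they are gross substitutes.

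In an optimal allocation, buyer 2 receives a spanning set of the dual. Buyer 1 therefore receives a set that is independent in the second matroid and has maximum value among such sets. Its heaviest subset independent in the first matroid is a maximum-weight common independent set.

In both markets, the greedy algorithm answers a demand or value query with one round of rank queries. Theorems A and B now give part 3. $\blacksquare$
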